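\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\cl}[1]{\mathsf{#1}}

\begin{document}

\title[The Complexity of Irreducibility]
      {The Complexity of deciding whether an Algebraic Set is Irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent To decompose the solution set of a polynomial system
numerically, one computes points in every dimension, discards those on
components of higher dimension, and groups the rest into irreducible
components.  The best known bounds for deciding whether there is just one
component were $\cl{coNP}$-hardness and membership in $\cl{PSPACE}$.  We
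show that for this question the grouping can be avoided.  Irreducibility
of constructible sets is equivalent, under randomized polynomial time
reductions, to containment in a Zariski closure, and so it lies in the
counting hierarchy.  The components over the rationals can be counted in
that hierarchy as well.  The upper bounds use the recent zero-free
half-plane for Dedekind zeta functions.  In the other direction,
irreducibility is $\Pi_2^p$-hard already for algebraic sets of dimension
one, and analytic irreducibility at a point is $\cl{PSPACE}$-hard.

\bigskip

\noindent {\bf AMS Subject Classification.} 14Q20, 65H14, 68Q17.

\noindent {\bf Keywords.} polynomial system, irreducible components,
numerical algebraic geometry, Zariski closure, counting hierarchy.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a system $f=(f_1,\ldots,f_N)$ of polynomials in
$\zz[x_1,\ldots,x_n]$, with solution set $V\subset\cc^n$.  The cascade of
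homotopies of Sommese and Verschelde~\cite{SV} finds generic points on all
irreducible components of~$V$.  Two tasks then remain.  The first, raised
at the end of~\cite{SV}, is to remove the {\em junk}, that is, the points
computed in dimension $k$ which lie on components of higher dimension.
The second is to sort the remaining points into components~\cite{SVW}.
This paper is about the intrinsic difficulty of these tasks.

\smallskip

The simplest question that involves both is whether $V$ is irreducible.
B\"urgisser and Cucker asked for its complexity~\cite[Problem 8.5]{BC}.
It is $\cl{coNP}$-hard, and B\"urgisser and Scheiblechner~\cite{BS} placed
it in $\cl{PSPACE}$.  Connectedness of $V$ is
$\cl{PSPACE}$-hard~\cite{Sch}, so one might expect the same of
irreducibility.  Garg, Oliveira and Saxena~\cite{GOS} showed under the
generalized Riemann hypothesis (GRH) that the problem is in the polynomial
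hierarchy when the $f_i$ generate a radical ideal.  In that case the
Jacobian matrix reveals the components of lower dimension.  Andrews, Garg,
Oliveira and Schost~\cite{AGOS} computed the equidimensional decomposition
of any $V$ in the counting hierarchy
$\cl{CH}=\cl{PP}\cup\cl{PP}^{\cl{PP}}\cup\cdots\subset\cl{PSPACE}$.  For
irreducible components they record polynomial space as the best bound.

\smallskip

We take as input a straight-line program for $f$, with operations
$+,-,\times$ and the constant~$1$.  This covers the dense and the sparse
encodings.  We also allow {\em constructible} sets, given by a Boolean
formula in the conditions $f_i=0$.  The size of the input is denoted
by~$s$.  The components of a constructible set $S$ are those of its
closure $\overline S$, which is the same in the Zariski and in the
Euclidean topology.  We call $S$ irreducible if it has exactly one
component.

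The {\em closure problem} is to decide, given constructible sets
$A\subset\cc^a$ and $B\subset\cc^{a+b}$, whether
$A\subset\overline{\pi(B)}$, where $\pi$ is the projection onto~$\cc^a$.
With $A$ a point, this includes the approximate polynomial satisfiability
problem of~\cite{GSS}.  Our method is summarized in the following
algorithm.

\begin{algorithm}\label{alg} {\rm Irreducibility test.

\smallskip

\begin{tabular}{lr}
Input: $S\subset\cc^n$. & {\em constructible set} \\
Output: whether $S$ is irreducible. & \\[1ex]
if $S=\emptyset$ then return no; & \\
for $k$ from $n$ down to $0$ do & \\
\ \ \ if Large$(S,k)$ & {\em count points modulo primes} \\
\ \ \ \ \ \ and not Above$(S,k)$ & {\em one closure problem} \\
\ \ \ then return no; & \\
end for; & \\
return yes. &
\end{tabular}}
\end{algorithm}

Section two defines the two predicates, and section three applies the
algorithm to an example.  The arithmetic background is collected in
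section four.  Our main results, proved in sections two and five, are:
\begin{enumerate}
\item irreducibility of constructible sets is equivalent to the closure
      problem under randomized polynomial time reductions, and lies
      in~$\cl{CH}$;
\item the number of components of $V$ over $\qq$ in each dimension can be
      computed in $\cl{FP}^{\cl{CH}}$, and in the top dimension this
      problem is $\#\cl{P}$-complete under Turing reductions;
\item irreducibility of $V$ is $\Pi_2^p$-hard, even if $\dim V=1$; and
\item irreducibility of the analytic germ of $V$ at the origin is
      $\cl{PSPACE}$-hard, even if $V$ is an irreducible complete
      intersection.
\end{enumerate}
So, unless $\cl{CH}=\cl{PSPACE}$, irreducibility is easier than both
connectedness and local irreducibility.

The idea of counting factors by averaging over primes is
Weinberger's~\cite{Wei}.  Koiran~\cite{Koi96} used counts of primes in
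Arthur--Merlin protocols, and~\cite{GOS} combined his method with the
Lang--Weil estimate.  Our protocol for Large follows~\cite{GOS}.  These
works assume GRH.  We use instead the zero-free half-plane of the recent
preprints~\cite{CT,Liu}, quoted as Theorem~\ref{pit}.  None of our hardness
results depends on it.

We do not settle the whole decomposition problem.  We obtain the exact
number of components over $\cc$ only when it is polynomially bounded, and
we do not obtain the degrees of the individual components.

\section{A Reduction to the Closure Problem}

Call a quantity {\em bounded} if it is at most $2^{s^{O(1)}}$, with an
absolute implied constant.  The height of an integer polynomial is the
largest bit length of a coefficient.  A polynomial is bounded if it has
$s^{O(1)}$ variables, integer coefficients, and bounded degree and height.
A formula is bounded if it is a Boolean combination of $s^{O(1)}$
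equations given by bounded polynomials.  Our inputs are bounded formulas.
If such a formula defines $S$, then $S(\ff_p)$ is its set of solutions
over~$\ff_p$.  {\em Almost all} primes means all but a bounded number.
We write $\sP_X$ for the set of primes in $(X,2X]$.

\begin{lemma}\label{key}
Let $S$ be defined by a bounded formula, let $\dim S\le k$, and let
$1\le t\le s$.  Let $m$ be the number of $k$-dimensional components
of~$S$, and let $q$ be the number of their orbits under
${\rm Gal}(\overline\qq/\qq)$.  There are bounded numbers $E\ge m$ and
$X_0$, and integers $0\le r(p)\le m$, such that for all $X\ge X_0$:
\begin{enumerate}
\item $|\,\#S(\ff_p)/p^k-r(p)|\le 1/10$ for all but at most $E$ primes
      $p\in\sP_X$;
\item the average of $r(p)$ over $\sP_X$ is within $1/10$ of $q$; and
\item if $m\ge t$, then $r(p)\ge t$ for at least $\sqrt X$ primes
      $p\in\sP_X$.
\end{enumerate}
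\end{lemma}

\begin{proof}
If $m=0$, take $r=0$ and use Lemma~\ref{upper}.  Otherwise let $W$ be the
union of the $k$-dimensional components.  By B\'ezout's inequality $m$ is
bounded.

We first pass to a hypersurface by Kronecker's parametrization.  Choose a
smooth point on each component of~$W$.  A $k\times n$ matrix $\lambda$ is
invertible on all $m$ tangent spaces unless a certain nonzero polynomial
of degree $km$ vanishes at~$\lambda$.  So there is such a $\lambda$ with
bounded integer entries, and it maps each component of $W$ dominantly
to~$\cc^k$.  The image of $W\times\cc^n$ under
$(x,u)\mapsto(u,\lambda x,u\cdot x)$ is dense in a hypersurface defined
over~$\qq$.  Let $F\in\zz[u,z,y]$ be its primitive squarefree equation.
The image of $S\times\cc^n$ is not dense in $\cc^{n+k+1}$, so $F$ is
bounded by Theorem~\ref{tools}(2,3).  Over $\overline{\qq(z)}$ we have
\begin{equation}\label{kronecker}
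  F(u,z,y)=c(z)\prod_{x\in W,\ \lambda x=z}(y-u\cdot x).
\end{equation}
Choose $u^0\in\zz^n$ with bounded entries which separates the points $x$
in this product.  Let $G(z,y)$ be the primitive part of $F(u^0,z,y)$ as a
polynomial in~$y$.  It is bounded and squarefree.  Put $T=G^{-1}(0)$ and
\[
  \alpha(x)=(\lambda x,u^0\cdot x),\qquad
  \beta(z,y)=-\frac{\nabla_uF(u^0,z,y)}{F_y(u^0,z,y)} .
\]
By~(\ref{kronecker}), $\alpha$ and $\beta$ are inverse birational maps
between $W$ and~$T$.  They are defined over $\qq$, so $T$ has $m$
components in $q$ orbits.

Let $S^\circ$ consist of the $x\in S$ such that $\alpha(x)\in T$, the
denominator of $\beta$ is nonzero at $\alpha(x)$, and
$\beta(\alpha(x))=x$.  Let $T^\circ$ consist of the $w\in T$ such that
this denominator is nonzero at $w$, $\beta(w)\in S$, and
$\alpha(\beta(w))=w$.  Over every field, $\alpha$ maps $S^\circ$
bijectively onto $T^\circ$.  The complex sets $S\setminus S^\circ$ and
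$T\setminus T^\circ$ have dimension less than $k$ and are defined by
bounded formulas.  We apply Lemma~\ref{upper} to them and
Lemma~\ref{hyper} to~$G$.  For almost all $p$ this gives
\[
  |\,\#S(\ff_p)-r(p)p^k|\le Ep^{k-1/2}
\]
with $E$ bounded.  Here $r(p)$ is the number of roots in $\ff_p$ of a
bounded, monic, squarefree polynomial $R$ of degree $m$, which has $q$
irreducible factors over~$\qq$.  The first assertion follows.

Let $K$ be the number field defined by one of these factors.  Its degree
and $\log|d_K|$ are bounded.  If $p\nmid{\rm disc}(R)$, the roots of the
factor in $\ff_p$ correspond to the prime ideals of $K$ of norm~$p$.  At
most $[K:\qq]\sqrt{2X}$ prime ideals have a composite norm not
exceeding~$2X$.  Theorem~\ref{pit}, applied to these fields and to $\qq$,
therefore gives
\[
  \Bigl|\sum_{p\in\sP_X}r(p)-q\,\#\sP_X\Bigr|\le E'X^{1-\eta}
\]
with $E'$ bounded.  Since $\#\sP_X$ has order $X/\log X$, we have the
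second assertion.

For the third, let $\theta_1,\ldots,\theta_t$ be distinct roots of $R$,
and let $L$ be the field they generate.  Its degree is at most $m^t$,
which is bounded.  It has a primitive element $\sum w_i\theta_i$ with
integers $0\le w_i\le m^{2t}$, so $\log|d_L|$ is bounded too.  By
Theorem~\ref{pit}, once $X$ exceeds a bounded number, $L$ has at least
$\#\sP_X/2$ prime ideals with norm in~$\sP_X$.  At most $m^t$ of them have
the same norm~$p$.  If $p\nmid{\rm disc}(R)$, the residues of the
$\theta_i$ modulo such an ideal are $t$ distinct roots of $R$ in~$\ff_p$.
For a suitable $X_0$ this yields $\sqrt X$ primes.
\end{proof}

The numbers $E$ and $X_0$ can be taken to be $2^{s^c}$ for fixed
exponents~$c$, so an algorithm may use them.  We now define the predicates
of Algorithm~\ref{alg}:
\begin{enumerate}
\item Large$(S,k)$ holds if $\dim S>k$, or if $S$ has at least two
      components of dimension $k$; and
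\item Above$(S,k)$ holds if every component of $S$ has dimension greater
      than~$k$.
\end{enumerate}
For an algebraic set, Above says that the cascade produces nothing but
junk in dimensions $k$ and below.

\begin{lemma}\label{large}
The predicate {\rm Large} is in $\cl{AM}$.
\end{lemma}

\begin{proof}
Fix a bounded $X\ge X_0$ with $\sqrt X\ge1001E$.  If Large$(S,k)$ fails,
then by Lemma~\ref{key} at most $E$ primes of $\sP_X$ have
$\#S(\ff_p)>1.1\,p^k$.  If it holds, at least $1000E$ of them have
$\#S(\ff_p)\ge1.9\,p^k$.  To see this, apply the lemma in dimension
$\dim S$, with $t=2$ if $\dim S=k$ and with $t=1$ if $\dim S>k$.

Arthur picks a pairwise independent hash function with between $20E$ and
$40E$ values, and Merlin names a prime $p\in\sP_X$ that is hashed to zero.
They then run the protocol of Goldwasser and Sipser~\cite{GS}, with error
$1/10$, to distinguish $\#S(\ff_p)\ge1.9\,p^k$ from
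$\#S(\ff_p)\le1.1\,p^k$.  Primality and membership in $S(\ff_p)$ are
checked in polynomial time.  If Large holds, a suitable prime is hashed to
zero with probability at least $24/25$, by Chebyshev's inequality.  If
Large fails, an exceptional prime is hashed to zero with probability at
most $1/20$.  The number of rounds is constant, so the predicate is
in~$\cl{AM}$ by~\cite{BM}.
\end{proof}

\begin{lemma}\label{above}
With $L$ ranging over the $k\times n$ complex matrices, put
\begin{align*}
  A_k&=\{(x,L,0)\mid x\in S\},\\
  B_k&=\{(x,L,u)\mid x\in S,\ x+u\in S,\ Lu=0,\ u\ne0\}.
\end{align*}
Then {\rm Above}$(S,k)$ holds if and only if $A_k\subset\overline{B_k}$.
\end{lemma}

\begin{proof}
The set $S$ contains a dense open subset $U$ of $\overline S$ consisting
of smooth points.  Suppose that all components have dimension greater
than~$k$.  For $x\in U$ and any $L$, the set $U\cap(x+\ker L)$ has
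positive dimension at $x$, so $(x,L,0)\in\overline{B_k}$.  These points
are dense in~$A_k$.

If some component has dimension at most $k$, choose $x\in U$ on it, and
choose $L$ injective on the tangent space $T_xU$.  Suppose that points
$(x_j,L_j,u_j)$ of $B_k$ converge to $(x,L,0)$.  As $U$ is a manifold,
every accumulation point of the secant directions $u_j/\|u_j\|$ is a unit
vector in~$T_xU$.  It also lies in $\ker L$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
The closure problem reduces in polynomial time to irreducibility of
constructible sets.  Conversely, irreducibility reduces in randomized
polynomial time to the closure problem.  Both reductions are many-one.
Irreducibility is in $\cl{CH}$.
\end{theorem}

\begin{proof}
If Large$(S,k)$ holds and Above$(S,k)$ fails, then $S$ has at least two
components.  Conversely, if $S$ has at least two components, this
combination occurs when $k$ is the smallest dimension of a component.  So
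Algorithm~\ref{alg} is correct.

By Lemma~\ref{large}, we can construct in randomized polynomial time
Boolean formulas $\phi_0,\ldots,\phi_n$ such that, with probability at
least $1-2^{-s}$, each $\phi_k$ is satisfiable exactly when Large$(S,k)$
holds.  Regard the set $Z_k$ of satisfying assignments of $\phi_k$ as a
finite constructible set.  By Lemma~\ref{above}, the statement
``Large$(S,k)$ implies Above$(S,k)$'' becomes
\[
  Z_k\times A_k\subset\overline{Z_k\times B_k}.
\]
The statement $S\ne\emptyset$ is a closure problem with $a=0$.  To combine
these $n+2$ instances into one, pad them with zero coordinates and take
their disjoint union, using one more coordinate as a label.

The condition $A\subset\overline{\pi(B)}$ says that for all $x\in A$ and
$\varepsilon>0$ there exists $w\in B$ with
$\|x-\pi(w)\|^2<\varepsilon$.  Real sentences with two blocks of
quantifiers, whose polynomials are given by straight-line programs, can be
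decided in $\cl{CH}$~\cite{OAI2}.  As $\cl{CH}$ is closed under randomized
reductions, irreducibility is in~$\cl{CH}$.

For the other reduction, take an instance $(A,B)$ of the closure problem.
After adding variables for inverses and truth values, we may assume that
$B$ is the zero set of polynomials $G_i(x,y)$, with $x\in\cc^a$ and
$y\in\cc^b$.  By Theorem~\ref{tools}(4), $\overline{\pi(B)}$ is the common
zero set of polynomials $P(x)$ of bounded degree.  By
Theorem~\ref{tools}(1), each of them satisfies an identity
\begin{equation}\label{null}
  P^e=\sum_iG_iH_i,\qquad \deg H_i\le M,
\end{equation}
where $M=2^{s^c}$ for a fixed~$c$.  Put $y_0=1$.  Let $Y$ be the set of
points
\[
  (x,\tau,\tau y,v),\qquad \tau\ne0,\qquad
  v_{ij}=G_i(x,y)\,y_j^M\quad(0\le j\le b).
\]
It is isomorphic to $\cc^a\times\cc^*\times\cc^b$, hence irreducible.
Clearing powers of $\tau$ and squaring repeatedly, we get a description of
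$Y$ of polynomial size.

We claim that $(x^*,0,0,0)\in\overline Y$ if and only if
$x^*\in\overline{\pi(B)}$.  If $(x,y)\in B$ and $x\to x^*$, then $v=0$,
and we can let $\tau$ tend to zero so fast that $\tau y\to0$.  Conversely,
if $x\to x^*$ and $v\to0$, then the right side of~(\ref{null}) tends to
zero, so that $P(x^*)=0$ for each~$P$.  This proves the claim.  Since $Y$
does not lie in the hyperplane $\tau=0$, the set $Y\cup(A\times\{0\})$ is
irreducible exactly when $A\subset\overline{\pi(B)}$.
\end{proof}

\section{A Worked Out Example}

We compare the example $f$ of~\cite{SV} with a second system $g$:
\[
  f=\left[\begin{array}{c}x_1^2x_2\\ x_1^2(x_2^2+x_1)\end{array}\right],
  \qquad
  g=\left[\begin{array}{c}(x_1^2-2x_2^2)(x_1-1)\\
                          (x_1^2-2x_2^2)(x_2-1)\end{array}\right].
\]
The solution set of $f$ is the line $x_1=0$.  Three paths of the cascade
end at the origin, which is junk.  There are $p$ solutions modulo every
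prime, so Large holds for $k=0$ only.  The secants $u=(0,\varepsilon)$
show that Above holds for $k=0$, and the algorithm answers yes.  The
multiplicity of the line plays no role.

\smallskip

The solution set of $g$ consists of the point $(1,1)$ and two conjugate
lines.  For odd $p$ there are $2p$ solutions if $p\equiv\pm1\pmod 8$, and
two solutions otherwise.  Thus for $k=1$ the number $r(p)$ is $2$ or~$0$,
each for half of the primes.  Its average shows one component of dimension
one over~$\qq$.  Its maximum shows two over~$\cc$, and the algorithm
answers no.  The isolated point disappears in the error term of these
counts.  It is detected by the failure of Above for $k=0$.

\section{Reduction modulo Primes and a Prime Ideal Theorem}

We begin with the facts from effective algebraic geometry that we use.
The degree of an algebraic set is the sum of the degrees of its
components, and $\|g\|$ is the largest modulus of a coefficient of~$g$.

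\begin{theorem}\label{tools}
Let the numbers of variables and of given polynomials be $s^{O(1)}$.
\begin{enumerate}
\item {\rm\cite{Kol,KPS}} If $P$ and the $G_i$ have bounded degree and $P$
  vanishes on the common complex zeroes of the $G_i$, then
  $P^e=\sum G_iH_i$, with $e$ and the degrees of the $H_i$ bounded.  If
  bounded polynomials have no common complex zero, then the ideal they
  generate over $\zz$ contains a nonzero integer of bounded height.
\item {\rm\cite{FGM}} A projection of a complex set defined by a bounded
  formula is a Boolean combination of a bounded number of zero sets of
  bounded polynomials.  If it is not dense, a nonzero bounded polynomial
  therefore vanishes on it.
\item {\rm(Gelfond)} If $G=\prod g_i$ has degree $\delta$ in $\nu$
  variables, then $\prod\|g_i\|\le e^{\nu\delta}\|G\|$.
\item {\rm\cite{Hei,CM}} Over an algebraically closed field, equations of
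  degree at most $\delta$ in $\nu$ variables define a set of degree at
  most $\delta^\nu$.  Taking the closure of a projection does not raise
  the degree.  A set of degree $\Delta$ is cut out by polynomials of
  degree at most~$\Delta$.  Over $\overline\ff_p$, if it has dimension at
  most $j$, it has at most $\Delta p^j$ points with coordinates in~$\ff_p$.
\item {\rm\cite{Kal}} For $\nu\ge2$ and bounded $\delta\ge2$ there are
  integer forms $\Phi$ of bounded degree and height with the following
  property.  Over any field, a polynomial of degree at most $\delta$ in
  $\nu$ variables is absolutely irreducible of degree $\delta$ if and only
  if some $\Phi$ is nonzero at its vector of coefficients.
\item {\rm\cite{CM}} The number of zeroes in $\ff_p^\nu$ of an absolutely
  irreducible polynomial over $\ff_p$ of degree $\delta$ differs from
  $p^{\nu-1}$ by at most $\delta^2p^{\nu-3/2}+5\delta^{13/3}p^{\nu-2}$.
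\end{enumerate}
\end{theorem}

\begin{theorem}[Prime Ideal Theorem]\label{pit}
There are absolute constants $C$ and $0<\eta\le1/2$ such that, for every
number field $K$ with discriminant $d_K$ and every $X\ge2$, the number of
prime ideals of norm at most $X$ differs from ${\rm Li}(X)$ by at most
\[
  C\,X^{1-\eta}\,([K:\qq]+\log|d_K|).
\]
\end{theorem}

Under GRH this is classical~\cite{LO}.  By~\cite[Theorem 1.1]{FSW} it is
enough that $\zeta_K$ have no zeroes with real part greater than a fixed
number less than one.  Building on~\cite{OAI1}, Cureton and
Thorner~\cite[Theorem 1.1]{CT} give such a half-plane for all number
fields, see also Liu~\cite{Liu}.  We use these preprints as stated.

\begin{lemma}\label{upper}
Let $S\subset\cc^n$ be defined by a bounded formula, with $\dim S\le j$.
There is a bounded $E$ such that $\#S(\ff_p)\le Ep^j$ for almost all~$p$.
If $S$ is empty, so is $S(\ff_p)$ for almost all $p$.
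\end{lemma}

\begin{proof}
Split the formula into a bounded number of conjunctions of equations and
inequations.  In each, replace the inequations by one equation in a new
variable.  If $S$ is empty, Theorem~\ref{tools}(1) gives for each
conjunction a nonzero integer of bounded height.  There are no solutions
over $\overline\ff_p$ unless $p$ divides one of these integers.

Now let $0\le j<n$.  For any $j+1$ of the coordinates,
Theorem~\ref{tools}(2) gives a nonzero bounded polynomial $P$ in them that
vanishes on~$S$.  For almost all $p$, each $P$ stays nonzero modulo~$p$.
By the empty case, applied to $S\cap\{P\ne0\}$, it also vanishes on
$S(\overline\ff_p)$ for almost all~$p$.  So the closure of
$S(\overline\ff_p)$ has dimension at most~$j$, and we conclude by
Theorem~\ref{tools}(4).
\end{proof}

\begin{lemma}\label{hyper}
Let $G$ be a bounded squarefree polynomial of degree $\delta\ge1$ in $\nu$
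variables, with $m$ irreducible factors over $\cc$ and $q$ over~$\qq$.
There is a bounded, monic, squarefree polynomial $R$ in one variable, of
degree $m$ and with $q$ irreducible factors over $\qq$, such that for
almost all $p$
\[
  |\,\#\{w\in\ff_p^\nu\mid G(w)=0\}-r(p)p^{\nu-1}|
  \le7\delta^5p^{\nu-3/2},
\]
where $r(p)$ is the number of roots of $R$ in $\ff_p$.
\end{lemma}

\begin{proof}
Write $G=c\,g_1\cdots g_m$, where the $g_i$ are irreducible over
$\overline\qq$ with lexicographic leading coefficient~$1$.  Each $g_i$ has
norm at least one at every place.  By Gauss's lemma the coefficients of
$cg_i$ are therefore algebraic integers, and by Theorem~\ref{tools}(3)
$\log\|cg_i\|$ is bounded.

Choose a linear form in the coefficients, with integer weights between $0$
and $m^2$, that takes distinct values $\theta_i$ on the~$cg_i$.  The
Galois group permutes the $\theta_i$ as it permutes the~$g_i$.  So
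$R(z)=\prod(z-\theta_i)$ is bounded and has $q$ irreducible factors.  For
each nonlinear $g_i$, Theorem~\ref{tools}(5) gives a form with
$\Phi(cg_i)\ne0$.  The norm of this algebraic integer has bounded height.
We discard the primes that divide $c$, ${\rm disc}(R)$, or one of these
norms.

For any other $p$, reduce modulo a place of $\overline\qq$ above~$p$.  The
reductions $\bar g_i$ are absolutely irreducible and have leading
coefficient~$1$.  They are distinct because the $\bar\theta_i$ are.
Frobenius permutes them as it permutes the $\bar\theta_i$, so exactly
$r(p)$ of them are defined over~$\ff_p$.  To these we apply
Theorem~\ref{tools}(6).  An $\ff_p$-point of any other factor lies on a
conjugate factor as well.  By Theorem~\ref{tools}(4), at most
$\delta^2p^{\nu-2}$ points of $\ff_p^\nu$ lie on two distinct factors.
Adding the errors gives the estimate.
\end{proof}

\section{Applications and Lower Bounds}

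We give two further uses of Lemma~\ref{key}, followed by two families of
hard systems.  We repeatedly homogenize straight-line programs.  This is
done gate by gate, with the degrees at each addition matched by repeated
squaring, and it keeps the size polynomial.

\subsection{Counting components}

Let $m_k$ be the number of $k$-dimensional components of the algebraic set
$V$ over $\cc$, and let $q_k$ be their number over~$\qq$.

\begin{theorem}\label{count}
Given $f$, and $t$ in unary, all the numbers $q_k$ and $\min(m_k,t)$ can
be computed in $\cl{FP}^{\cl{CH}}$.  Computing $q_{\dim V}$, taken as zero
if $V=\emptyset$, is $\#\cl{P}$-complete under Turing reductions.
\end{theorem}

\begin{proof}
The case $V=\cc^n$ is an identity test.  Otherwise homogenize the $f_i$
and multiply them by~$x_0$.  The components of the resulting projective
set are the closures of those of $V$ and the hyperplane at infinity, which
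we subtract at the end.

The main result of~\cite{AGOS} is that the Chow form $C_k$ of the
$k$-dimensional part of a projective set is computed by uniform threshold
circuits of constant depth and size $2^{s^{O(1)}}$.  Thus, with
denominators cleared, $C_k$ is bounded and the bits of its coefficients
are computable in~$\cl{CH}$.  It has $m_k$ distinct irreducible factors
over $\cc$ and $q_k$ over~$\qq$.  Exponentially long sums and products,
and division with remainder, preserve computability in
$\cl{CH}$~\cite{HAB}.  So we can count the zeroes of $C_k$ modulo a
bounded prime~$p$.

Apply Lemma~\ref{key} to the hypersurface $C_k=0$ in $\cc^\nu$, where
$\nu=(k+1)(n+1)$.  Divide the number of zeroes by $p^{\nu-1}$, round it,
and cap it at~$E$.  The result $\hat r(p)$ equals $r(p)$ for all but at
most $E$ primes of~$\sP_X$.  For $X$ large but bounded, $q_k$ is the
integer nearest to the average of $\hat r(p)$.  For $j\le t$, we have
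$m_k\ge j$ exactly when $\hat r(p)\ge j$ for more than $E$ primes
of~$\sP_X$.  This proves the first statement.

For the second, we apply Lemma~\ref{key} to $V$ itself.  With an oracle in
the polynomial hierarchy $\cl{PH}$, one can count to within a factor of
two~\cite{Sto}.  This determines $k=\dim V$.  Indeed, for $j>k$ all but at
most $E$ primes have $\#V(\ff_p)\le0.1\,p^j$, whereas at least
$\sqrt X-E$ primes have $\#V(\ff_p)\ge0.9\,p^k$.  Keep the primes of
$\sP_X$ whose estimated count is at most $4Ep^k$.  All but at most $E$
primes are kept, and each kept prime has $\#V(\ff_p)\le8Ep^k$.  With
$M=(2X)^{k+1}$ and $X$ large but bounded, $q_k$ is the integer nearest to
\[
  \frac1{M\,\#\sP_X}\sum_{p\ {\rm kept}}\#V(\ff_p)\,\lfloor M/p^k\rfloor .
\]
The sum is a function in $\#\cl{P}^{\cl{PH}}$, a class contained in
$\cl{FP}^{\#\cl{P}}$~\cite{TW}.  For hardness, let $V$ be the set of
satisfying assignments of a Boolean formula.
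\end{proof}

\subsection{Monodromy groups}

Let $f(x;c)$ be a square system with parameters $c\in\cc^l$.  Consider the
tuples $(c,x^1,\ldots,x^t)$ in which the $x^i$ are distinct nonsingular
solutions at~$c$.  They form a constructible set $S$ that is \'etale
over~$\cc^l$.  Its components correspond to the orbits of the monodromy
group on $t$-tuples of distinct nonsingular solutions for generic~$c$.
There are at least two orbits exactly when Large$(S,l)$ holds.  By
Lemma~\ref{large}, this property is in $\cl{AM}$ for $t$ in unary, even
though the number of solutions may be exponential.

\subsection{A curve with isolated points}

Koiran~\cite{Koi00} gave evidence that detecting a component of prescribed
codimension is neither an existential nor a universal problem.  We show
that junk removal makes irreducibility hard for the second level of the
polynomial hierarchy.

\begin{theorem}\label{pi2}
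For algebraic sets of dimension one, defined by equations of degree at
most two, both irreducibility and the absence of isolated points are
$\Pi_2^p$-hard.
\end{theorem}

\begin{proof}
The sentence $\forall a\,\exists y\,\phi(a,y)$ is true exactly when the
Boolean map $(a,y,b)\mapsto(a,\phi(a,y)\wedge b)$ is onto.  So it suffices
to encode the surjectivity of a map $P:\{0,1\}^l\to\{0,1\}^k$ given by
formulas.  Write its coordinates $P_j$ as polynomials built from
$z_1,\ldots,z_l$ by the operations $1-g$ and~$gh$.  Let $e\ge1$ bound
their formal degrees, and put $M=2e+1$.  Let $Y$ be the curve
\[
  z_i^2-z_i=i\,t^M,\qquad i=1,\ldots,l .
\]
Its coordinate ring is finite and free over $\cc[t]$.  The discriminants
$1+4it^M$ are nonconstant, squarefree and pairwise coprime, hence
independent modulo squares.  So $Y$ is irreducible.

Define $Q_{z_i}=i$, $Q_{1-g}=Q_g$ and $Q_{gh}=Q_gh^2+gQ_h$.  By induction
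$g^2-g=t^MQ_g$ on~$Y$, and $\deg Q_{P_j}\le2e$.  Let $V$ be defined in the
variables $(t,w,v)$ by the polynomial equations
\[
  w_i^2-tw_i=i\,t^{M+2},\qquad
  t^ev_j=t^eP_j(w/t),\qquad
  v_j^2-v_j=t^MQ_{P_j}(w/t).
\]
Where $t\ne0$, the map $(t,z)\mapsto(t,tz,P(z))$ is an isomorphism from
$Y$ onto~$V$.  Since $Y$ is finite over the $t$-line, its whole image is a
closed irreducible curve.  The points of this curve with $t=0$ are the
$(0,0,P(z))$ with $z\in\{0,1\}^l$.  The points of $V$ with $t=0$ are all
the $(0,0,v)$ with $v\in\{0,1\}^k$.  So $V$ is irreducible if $P$ is onto,
and has an isolated point otherwise.

Adding one variable for each gate replaces $V$ by an isomorphic set with
equations of degree at most two.
\end{proof}

\subsection{The branches through a point}

The local irreducible decomposition~\cite{BHS} splits the germ of $V$ at a
point into analytic branches.  Following Scheiblechner~\cite{Sch}, we
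realize a graph by lines.  What we need in addition is that the lines be
cut out by only $r$ equations in~$\pp^r$.

\begin{theorem}\label{local}
Deciding whether $V$ has exactly one analytic branch at the origin is
$\cl{PSPACE}$-hard.  This holds even for irreducible complete
intersections defined by equations of degree at most two.
\end{theorem}

\begin{proof}
Take a halting polynomial space machine and an input.  Its configurations
$\gamma$ are strings of length $l$.  We may assume that it ends in one of
two stationary configurations, one accepting and one rejecting.  Form a
graph on the pairs $(\gamma,i)$ with $0\le i\le T=2^l-1$.  For $i<T$, join
$(\gamma,i)$ to $({\rm next}(\gamma),i+1)$, where invalid strings are left
unchanged.  Join each $(\gamma,T)$ with $\gamma\ne\gamma_{\rm acc}$ to
$(\gamma_{\rm rej},T)$.  So far there are two connected components.
Finally join $(\gamma_{\rm start},0)$ to $(\gamma_{\rm rej},T)$.  The
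graph is now connected exactly when the machine accepts.

Put $\nu=2l$.  Let $\Gamma$ be the bipartite graph on two copies of
$\{0,1\}^\nu$, with an edge $(a,b)$ if $a$ and $b$ are equal or adjacent.
It has the same number of connected components.  There is a short
straight-line program for a polynomial $\phi$ that is $0$ on the edges of
$\Gamma$ and $1$ on the other Boolean pairs.  In this program replace
$x_i$, $y_i$ and $1$ by $x_iy_0$, $x_0y_i$ and $x_0y_0$, and homogenize
with powers of $x_0y_0$.  We obtain the form
$x_0^ey_0^e\phi(x/x_0,y/y_0)$, for some $e\ge1$.  With $r=2\nu+1$, let
$Z\subset\pp^r$ be the zero set of the $r$ forms
\begin{equation}\label{graph}
  x_i(x_i-x_0),\qquad y_i(y_i-y_0),\qquad x_0^ey_0^e\phi(x/x_0,y/y_0),
\end{equation}
where $1\le i\le\nu$.  The first $2\nu$ forms define the union of the
lines that join a point $(1:a:0:0)$ to a point $(0:0:1:b)$, with $a$ and
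$b$ Boolean.  These lines meet only in such points.  The last form
restricts on each line to $\phi(a,b)x_0^ey_0^e$.  Thus $Z$ consists of the
vertices of $\Gamma$ and one line for each edge.

Write the forms~(\ref{graph}) as $F_1(v),\ldots,F_r(v)$, with
$v\in\cc^{r+1}$ and $d_i=\deg F_i$.  Define $V$ in the variables $v$ and
$c=(c_{ij})$ by
\begin{equation}\label{family}
  F_i(v)=\sum_{j=0}^rc_{ij}v_j^{d_i},\qquad i=1,\ldots,r .
\end{equation}
The pairs $(\xi,c)$ with $\xi\in\pp^r$ that satisfy~(\ref{family}) form an
affine bundle over~$\pp^r$.  Let $\widetilde V$ be the set of triples
$(\xi,c,v)$, where $(\xi,c)$ is such a pair and $v$ is on the line~$\xi$.
It is smooth and irreducible, of dimension $r(r+1)+1$.

Forgetting $\xi$ gives a proper map $\rho:\widetilde V\to V$, which is an
isomorphism over $v\ne0$.  It is also onto the locus $v=0$, because $r$
forms always have a common zero in~$\pp^r$.  Hence $V$ is irreducible of
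codimension $r$, and $\rho$ is birational.  By Zariski's connectedness
theorem, the induced map from $\widetilde V$ onto the normalization of $V$
has connected fibers.  The branches of $V$ at the origin correspond to the
points of the normalization above it, and therefore to the connected
components of $\rho^{-1}(0)=Z$.  So there is exactly one branch if and
only if the machine accepts.

Finally, add one variable and one equation for each gate.  All gates
vanish at the origin, so the germ at the origin is unchanged.
\end{proof}

\section{Conclusions and Future Directions}

To decide irreducibility one never needs to know which generic points
belong together.  Counts modulo primes replace the grouping, and the
remaining closure problem is, for constructible sets, exactly as hard as
the original question.  Theorem~\ref{local} shows that there is no such
shortcut for analytic germs, unless $\cl{CH}=\cl{PSPACE}$.

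\smallskip

Three questions remain.  The first is whether the exact numbers $m_k$, and
the degrees of the components, can be computed in $\cl{FP}^{\cl{CH}}$.
Our method needs primes modulo which all the counted components are
rational, and for exponentially many conjugate components these may be too
large.  The second is whether irreducibility of closed sets is as hard as
the closure problem.  The third goes back to~\cite{SV}: does a nonisolated
solution always have a short certificate of that fact?

\end{document}
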